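\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\tr}{tr}
\def\C{\mathbb{C}}\def\R{\mathbb{R}}\def\Q{\mathbb{Q}}\def\P{\mathbb{P}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cF{\mathcal{F}}\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}\def\cN{\mathcal{N}}\def\cO{\mathcal{O}}
\def\gB{\mathfrak{B}}\def\gE{\mathfrak{E}}\def\gc{\mathfrak{c}}
\def\cHom{\mathcal{H}om}
\def\delb{\overline{\partial}}\def\ep{\varepsilon}\def\om{\omega}\def\Om{\Omega}

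\title[Bounding pure sheaves]{Bounding pure sheaves on compact K\"ahler spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the semi-stable pure sheaves with given numerical invariants on a compact K\"ahler space form a bounded set, uniformly as the polarisation varies in a compact polytope. The sheaves may have any dimension, and their supports may be singular, reducible and non-reduced. The main step is to pull a stable bundle back to the blow-up of a moving point and to modify it along the exceptional divisor. The resulting hermitian Yang--Mills connections give a curvature bound that persists when the support degenerates.
\end{abstract}

\maketitle

\section{Introduction}

The construction of a compact moduli space of sheaves starts from a finiteness statement: the semi-stable sheaves with given invariants fit into finitely many families. In projective geometry this is due to Maruyama for torsion-free sheaves and to Simpson for pure sheaves (\cite{Mar,Sim}, see also \cite{Lan}). The proofs use hyperplane sections, and singular supports are handled by projecting them onto a linear space. Neither tool exists in K\"ahler geometry. Toma developed a notion of boundedness in that setting, and reduced the compactness of moduli spaces of pure sheaves to it \cite{To16,To20,To21}. In this paper we prove the K\"ahler version of Simpson's boundedness theorem.

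Let $X$ be a compact K\"ahler space, not necessarily smooth or reduced, and let $\cK$ be the convex hull of finitely many K\"ahler forms on $X$. A coherent sheaf $E$ has a homology Todd class $\tau(E)\in H_{2*}(X,\Q)$, and for $\om\in\cK$ we set
$$
\deg_p^\om(E)=\int_{\tau_p(E)}\om^p .
$$
These numbers replace the coefficients of the Hilbert polynomial. The sheaf $E$ is \emph{pure} of dimension $d$ if all its non-zero subsheaves have $d$-dimensional support. Its slope is then $\mu^\om(E)=\deg^\om_{d-1}(E)/\deg^\om_d(E)$, and $E$ is \emph{semi-stable} if no subsheaf has larger slope. A set of sheaves is \emph{bounded} if its members all occur, up to isomorphism, as fibres of one coherent sheaf on some $X\times T$ over a compact subset of the complex space $T$.

\begin{theorem}\label{theo:main}
Let $\gE$ be a set of pure sheaves of dimension $d$ on $X$. Assume that there is a constant $C$ such that for every $E\in\gE$:
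\begin{enumerate}[(i)]
\item $|\deg_p^\om(E)|\leq C$ for all $p$ and all $\om\in\cK$;
\item for some $\om\in\cK$, every non-zero subsheaf $F\subset E$ satisfies $\mu^\om(F)\leq C$.
\end{enumerate}
Then $\gE$ is bounded.
\end{theorem}

\begin{remark}
Condition (i) holds if $\tau(E)$ is fixed. When $\cK$ is a point, it is a bound on the Hilbert polynomial. The central difficulty is that the support of $E$ moves and degenerates. For instance, if $X$ is the total space of a fibration, the theorem bounds the semi-stable sheaves on all the fibres at once, including the singular and multiple ones.
\end{remark}

We single out two consequences. The first one concerns variation of the polarisation.

\begin{corollary}\label{cor:uniform}
On a compact K\"ahler manifold, the pure sheaves with a given Chern character that are semi-stable for some class in a given compact subset of the K\"ahler cone form a bounded set.
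\end{corollary}

For the second one, recall that Gieseker stability is defined by comparing the vectors $(\deg^\om_{d-1},\ldots,\deg^\om_0)/\deg_d^\om$ lexicographically.

\begin{corollary}\label{cor:compact}
Let $(X,\om)$ be a compact K\"ahler manifold, and fix a Chern character for which every Gieseker semi-stable pure sheaf is stable. Then the moduli space of these sheaves is compact.
\end{corollary}

Our starting point is the mechanism studied by Clarke and Tipler \cite{CT}. They pull a bundle back to a blow-up polarised by $[\om]-\ep D$, where $D$ is the exceptional divisor. They read its stability from the $\ep$-expansion of the slopes, and then follow the associated hermitian Yang--Mills (HYM) connections. Blow-ups of points had been considered in \cite{Buc,DS}. We use this mechanism with three changes: the centre is a point that moves, the bundle is modified along $D$, and $\ep$ is fixed in terms of Chern numbers. The variation of the HYM connections then gives information on the original bundle.

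Here is the outcome in the smooth case. Let $G$ be a bundle of rank $r$, put $\Delta(G)=c_1(G)^2-2r\ch_2(G)$, and let $\xi=c_1(\cO(1))$ on the space $\P(G)$ of rank one quotients. We call $G$ \emph{$k$-stable} if $\deg F-\frac{\rk F}{r}\deg G\leq-k$ for all subsheaves with $0<\rk F<r$.

\begin{theorem}\label{theo:nef}
Let $Y$ be a compact manifold of dimension $d\geq2$ with a K\"ahler class $\beta$, and let $G$ be a $2$-stable bundle of rank $r$ on $Y$. Put $\Delta=\Delta(G)\cdot\beta^{d-2}$. Let $0<\ep\leq1$ be such that $\mathrm{pr}_1^*\beta+\mathrm{pr}_2^*\beta-\ep D$ is nef on the blow-up of the diagonal of $Y\times Y$, and
\begin{equation}\label{eq:eps}
\ep^{-d}>\Delta+r+\frac{12r^2}{\beta^d}.
\end{equation}
Then the following class is nef on $\P(G)$:
\begin{equation}\label{eq:class}
r\xi-c_1(G)+\frac{r-1}2K_Y+(d-1)\Big(\frac{\Delta}{2\ep^{d-1}}+\frac{r-1}{\ep}\Big)\beta .
\end{equation}
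\end{theorem}

The curvature of $Y$ does not appear in this statement, and the nefness condition on $\ep$ passes from an ambient space to its subvarieties. This is why the estimate remains uniform when supports degenerate.

We end with earlier work. On projective manifolds, boundedness for a compact set of K\"ahler classes was proved for torsion-free sheaves by Greb and Toma \cite{GT}. Pavel, Ross and Toma \cite{PRT} treated pure sheaves of dimension two for compact sets of ample classes, and sheaves of higher dimension under restrictions on the compact set. Corollary \ref{cor:uniform} has no such restriction. For the non-algebraic problem see \cite{Tel,PT}. Recently Zhou \cite{Zho} proved boundedness for torsion-free sheaves on smooth K\"ahler surfaces, by combining bubble trees with H\"ormander's estimates, and he mentions work in progress of Teleman and Toma on that case.

We also use H\"ormander's estimates, but we take no Uhlenbeck limit. Several other ingredients have classical sources. The elementary modifications are those of Narasimhan and Ramanan \cite{NR}, and the use of Bogomolov's inequality to change polarisation follows \cite{Lan}. The positivity of the direct image of the discriminant goes back to the Weil--Petersson formula \cite{ST,BiS} and to Moriwaki \cite{Mor}. The patching of local Bergman kernels is Demailly's \cite{De92}.

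\subsection*{Outline:} Section \ref{sec:prelim} collects background material. In Section \ref{sec:blowup} we study HYM connections on the blow-ups and prove a singular version of Theorem \ref{theo:nef}. Section \ref{sec:laplace} turns it into a uniform bound on the number of small eigenvalues of a Laplace operator. In Section \ref{sec:perturbation} a perturbation argument produces finite-dimensional families from that bound. Theorem \ref{theo:main} and its corollaries are proved in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

All sheaves of $\cO$-modules are coherent unless they are sheaves of smooth or $L^2$ forms. When $d=1$, the number $\deg_{d-2}$ and all intersection numbers involving a $(d-2)$-th power are taken to be zero.

\subsection{Degrees and bounded sets}\label{sec:bounded}
We refer to \cite{Lev} and \cite[Section 2]{To21} for the class $\tau$. It is additive in exact sequences, it satisfies $f_*\tau(E)=\sum(-1)^j\tau(R^jf_*E)$ for proper maps, and on a manifold it is dual to $\ch(E)\Td$. If $\dim E\leq p$, then $\deg_p^\om(E)$ is the volume of the $p$-cycle of $E$ and the higher degrees vanish. The volumes of non-zero effective cycles have a positive lower bound, uniformly in $\om\in\cK$. Pure sheaves have Harder--Narasimhan filtrations \cite[Section 2]{To20}.

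Starting from bounded sets, one obtains bounded sets by taking kernels, images and cokernels of morphisms, extensions and tensor products (\cite[Proposition 3.4]{To16}, \cite[Section 5]{To21}). The same holds for sheaves $\cHom$ and for higher direct images under a map of compact spaces. Indeed, by generic flatness these operations commute with restriction to the fibres over a dense Zariski open set of parameters, and one concludes by induction on the dimension of the parameter space. For the same reason $\tau$ takes finitely many values on a bounded set. We will use Toma's version of Grothendieck's criterion.

\begin{theorem}[\cite{To16,To21}]\label{theo:toma}
On a compact K\"ahler space $(X,\om)$, a set of quotients of members of a bounded set is bounded as soon as all the degrees $\deg_p^\om$ are bounded on it.
\end{theorem}

\begin{lemma}\label{lem:quot}
Let $\gB$ be a bounded set on a compact K\"ahler space $(X,\om)$. There is a constant $A$ with the following property. If $f:Y\to X$ is a holomorphic map from a compact K\"ahler manifold, $B\in\gB$, and $Q$ is a quotient of $f^*B$, then $c_1(Q)+Af^*\om$ is pseudo-effective.
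\end{lemma}

\begin{proof}
We may assume that $Q$ is torsion-free. Its rank $\rho$ is bounded in terms of $\gB$. Let $\cB$ be a family containing $\gB$. The line bundle $\cO(1)$ on $\P(\Lambda^\rho\cB)$ is relatively ample. Hence it has a smooth metric whose curvature is at least $-A\om$ on each $\P(\Lambda^\rho\cB_t)$, for $t$ in a given compact set. The quotient $Q$ defines a meromorphic lift of $f$ to $\P(\Lambda^\rho B)$. On a resolution of this lift, $\det Q$ is the sum of the pullback of $\cO(1)$ and an effective divisor.
\end{proof}

\subsection{Slope stability for nef classes}
Let $Y$ be a compact K\"ahler manifold of dimension $d$, and let $\gamma$ be a nef class with $\gamma^d>0$. For a torsion-free sheaf $H$ and a subsheaf $F$, we define the \emph{excess}
$$
e(F)=\Big(c_1(F)-\frac{\rk F}{\rk H}c_1(H)\Big)\cdot\gamma^{d-1}.
$$
Thus $H$ is $k$-stable if $e(F)\leq-k$ whenever $0<\rk F<\rk H$. We write $\mu_{\min}(H)$ for the infimum of $c_1(Q)\cdot\gamma^{d-1}/\rk Q$ over the non-zero torsion-free quotients $Q$ of $H$.

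When $\gamma$ is K\"ahler, stable bundles carry HYM connections \cite{Don,UY}. Moreover, semi-stable torsion-free sheaves satisfy $\Delta\cdot\gamma^{d-2}\geq0$, and their tensor products modulo torsion are semi-stable \cite{BS}. We need the following limiting forms of these facts.

\begin{lemma}\label{lem:ineq}
Let $H$ and $H'$ be torsion-free sheaves on $Y$.
\begin{enumerate}[(i)]
\item Every real $(1,1)$-class $\zeta$ satisfies $\zeta^2\cdot\gamma^{d-2}\leq(\zeta\cdot\gamma^{d-1})^2/\gamma^d$.
\item If all subsheaves of $H$ have excess at most $m\geq0$, then
$$\Delta(H)\cdot\gamma^{d-2}\geq-(\rk H)^2m^2/\gamma^d.$$
\item $\mu_{\min}(H\otimes H')\geq\mu_{\min}(H)+\mu_{\min}(H')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $\gamma$ is K\"ahler. Then (i) is the Hodge index theorem, and (iii) follows from the Harder--Narasimhan filtrations. For (ii), let $H_j$ be the Harder--Narasimhan factors, of ranks $r_j$. Put $r=\rk H$ and $\zeta_j=c_1(H_j)/r_j-c_1(H)/r$. Then $|\zeta_j\cdot\gamma^{d-1}|\leq m$, and we apply (i) to the identity
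\begin{equation}\label{eq:additivity}
\frac{\Delta(H)}r=\sum_j\frac{\Delta(H_j)}{r_j}-\sum_jr_j\zeta_j^2 ,
\end{equation}
which holds for any filtration with factors of positive rank.

In general, replace $\gamma$ by $\gamma+\delta\eta$ with $\eta$ K\"ahler. By Lemma \ref{lem:quot}, the degree of a quotient of $H$ or $H'$ decreases by at most $O(\delta)$, uniformly in the quotient. We can therefore let $\delta\to0$.
\end{proof}

\subsection{Families of supports}
We return to $X$ and $\cK$. The next lemma resolves all subvarieties of bounded volume inside finitely many manifolds.

\begin{lemma}\label{lem:models}
Fix $d\geq1$ and a bound on volumes. There are finitely many compact K\"ahler manifolds $(M,\eta)$ with holomorphic maps $M\to X$, and a constant $\ep_0>0$, with the following property. Let $Z\subset X$ be an irreducible reduced subvariety of dimension $d$ satisfying the volume bound, and let $V$ be its normalisation. Then one of the $M$ contains a submanifold $Y$ such that:
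\begin{enumerate}[(i)]
\item the map $Y\to X$ induces a resolution $\pi:Y\to V$;
\item $Y$ has trivial normal bundle, and its homology class lies in a fixed finite set;
\item if $f_1,f_2:W\to V$ are holomorphic maps from a compact K\"ahler manifold, and the ideal of the diagonal of $V\times V$ pulls back to the ideal of a divisor $D_W$, then $f_1^*\om+f_2^*\om-\ep D_W$ is nef for all $\om\in\cK$ and $0\leq\ep\leq\ep_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cycles in question lie in finitely many compact irreducible subspaces of the cycle space, and such subspaces are bimeromorphic to K\"ahler manifolds \cite{Fuj,Lie,Var}. By induction on their dimension, it is enough to treat a dense Zariski open subset of one of them, whose general member is reduced and irreducible.

Let $S$ be a smooth K\"ahler model of that subspace, $X'$ the normalisation of the universal cycle in $S\times X$, and $M\to X'$ a projective resolution. For general $s\in S$, the fibre $Y=M_s$ is smooth and maps bimeromorphically onto the corresponding cycle. By generic base change the direct image of $\cO_Y$ is $\cO_{X'_s}$, so $X'_s=V$. This gives (i) and (ii).

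Fix a K\"ahler form $\om_S$ on $S$. As $X'\to S\times X$ is finite, $\om'=\om+\om_S$ defines a K\"ahler class on $X'$. On the blow-up of the diagonal of $X'\times X'$, the ideal of the exceptional divisor $D'$ is relatively ample. Hence $\mathrm{pr}_1^*\om'+\mathrm{pr}_2^*\om'-\ep D'$ is K\"ahler for $0<\ep\leq\ep_0$. By convexity, one $\ep_0$ works for all of $\cK$. The pair $(f_1,f_2)$ lifts to this blow-up, and $\om_S$ vanishes on $V$, which proves (iii).
\end{proof}

We write $\beta=\pi^*\om$ on $Y$. It is nef, and $\beta^d$ has a uniform positive lower bound. By (ii), all intersection numbers of $\beta$, $\eta$ and the Chern classes of $Y$ are uniformly bounded, and $K_Y=K_M|_Y$.

The sheaves $\cO_Y$ form a bounded set on $M$. Hence the following sheaves on $X$ are bounded as well: $\cO_Z$, its ideal $I_Z$, the algebra $\cA=\cO_V$, the conductor $\gc=\cHom(\cA,\cO_Z)$, and $R^1\pi_*\cO_Y$. Here and below, a sheaf on $V$ is identified with its direct image on $X$.

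\section{Geometry of the blow-up}\label{sec:blowup}

In this section $V$ is a normal compact variety of dimension $d\geq1$, and $Y'\to V$ is a bimeromorphic morphism from a compact K\"ahler manifold. Let $Y^\circ\subset Y'$ be the largest open set on which it is an isomorphism. The complement of the image of $Y^\circ$ in $V$ has codimension at least two. We call a real divisor on $Y'$ \emph{exceptional} if it is supported outside $Y^\circ$.

Let $\beta$ be a nef class on $Y'$ with $v=\beta^d>0$. Let $G$ be a vector bundle of rank $r$ on $Y'$ that is $2$-stable for $\beta$, and put $\Delta=\Delta(G)\cdot\beta^{d-2}\geq0$. Write $p:P=\P(G)\to Y'$ and $P^\circ=p^{-1}(Y^\circ)$.

\subsection{A family of elementary modifications}
Blow up $P\times Y'$ along the graph of $p$. Let $D$ be the exceptional divisor, and let $q$ and $g$ be the projections to $P$ and to $Y'$. On $D$ we have $g=p\circ q$, so there is a tautological surjection $g^*G\to q^*\cO(1)|_D$. Its kernel $\cH$ is locally free. Since $\ch(\cH)=g^*\ch(G)-e^{\xi}(1-e^{-D})$, we have
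\begin{equation}\label{eq:DeltaH}
\Delta(\cH)=g^*\Delta(G)+2D\cdot q^*\big(r\xi-c_1(G)\big)-(r-1)D^2 .
\end{equation}
Over $P^\circ$, the ideal of the diagonal of $V\times V$ pulls back to $\cO(-D)$. After further blow-ups over $P\setminus P^\circ$, we obtain a compact K\"ahler manifold $W$ on which this ideal defines a divisor $D_W$. We keep the notation $q,g,D,\cH$ on $W$.

Throughout the section we fix $0<\ep\leq1$ satisfying (\ref{eq:eps}), and we \emph{assume that the class
$$
\Om=q^*p^*\beta+g^*\beta-\ep D_W
$$
is nef}. For $z\in P^\circ$, the fibre $W_z$ is the blow-up of $Y'$ at $p(z)$, and $\Om$ restricts to $\beta-\ep D$ on it.

\begin{lemma}\label{lem:stable}
For every $z\in P^\circ$, the bundle $\cH_z$ on $W_z$ is $1$-stable for $\Om$.
\end{lemma}

\begin{proof}
If $d=1$, then $\cH_z\subset G$ has colength one and the claim is clear. Let $d\geq2$. On $W_z$ we have
$$
\Om^d=v-\ep^d\geq v/2,\qquad D\cdot\Om^{d-1}=\ep^{d-1},\qquad D^2\cdot\Om^{d-2}=-\ep^{d-2},
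$$
and therefore $\Delta(\cH_z)\cdot\Om^{d-2}=\Delta+(r-1)\ep^{d-2}\leq\Delta+r$.

Let $m$ be the supremum of the excesses of the saturated subsheaves of intermediate rank. It is finite by Lemma \ref{lem:quot}. Suppose that $m>-1$, and choose such a subsheaf $F$, of rank $\rho$, with excess $e>\max(-1,m-1)$. Write
$$
\zeta=c_1(F)-\frac\rho rc_1(\cH_z)=\zeta_0+aD,
$$
with $\zeta_0$ pulled back from $Y'$. The direct image of $F$ is a subsheaf of $G$ with excess $\zeta_0\cdot\beta^{d-1}=:-b$, so $b\geq2$. Put
$$
u=a\ep^{d-1}=b+e .
$$
Then $u\geq1$, $b\leq2u$, $|e|\leq u$ and $m\leq u$. It follows that the subsheaves of $F$ and of $\cH_z/F$ have excess at most $2u$ in these sheaves. By Lemma \ref{lem:ineq}(ii),
$$
\Big(\frac{\Delta(F)}\rho+\frac{\Delta(\cH_z/F)}{r-\rho}\Big)\cdot\Om^{d-2}\geq-\frac{8ru^2}v .
$$
By Lemma \ref{lem:ineq}(i) on $Y'$,
$$
-\zeta^2\cdot\Om^{d-2}=a^2\ep^{d-2}-\zeta_0^2\cdot\beta^{d-2}\geq u^2\Big(\ep^{-d}-\frac4v\Big)>0 .
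$$
For the filtration $F\subset\cH_z$, the last sum in (\ref{eq:additivity}) equals $\frac{r}{\rho(r-\rho)}\zeta^2$. We obtain
$$
\Delta+r\geq\Delta(\cH_z)\cdot\Om^{d-2}\geq u^2\Big(\ep^{-d}-\frac{12r^2}v\Big),
$$
which contradicts (\ref{eq:eps}).
\end{proof}

\subsection{Variation of the HYM connections}
For a real $(1,1)$-class $\lambda$ on $P$, we write $\lambda\succeq0$ if there is an exceptional divisor $N$ such that, for every K\"ahler class $\kappa$ on $P$, the class $\lambda+p^*N+\kappa$ contains a closed positive current that is smooth on $P^\circ$. These classes form a convex cone, which contains the nef classes. The condition depends only on the image of $\lambda$ in $H^2(P^\circ,\R)$, because the kernel of the restriction map is spanned by the pullbacks of exceptional divisors.

\begin{lemma}\label{lem:WP}
Let $\sigma$ be a real $(1,1)$-class on $Y'$ with $\sigma\cdot\beta^{d-1}=\ep^{d-1}$. Then
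$$
q_*\big(\Delta(\cH)\cdot\Om^{d-1}\big)\succeq0,\qquad -q_*\big((g^*\sigma-D)^2\cdot\Om^{d-1}\big)\succeq0 .
$$
\end{lemma}

\begin{proof}
Let $\eta_W$ be a K\"ahler form on $W$, and let $\Om_\delta$ be a K\"ahler form in the class $\Om+\delta\eta_W$. We will show that for small $\delta>0$ the class $q_*(\Delta(\cH)\cdot\Om_\delta^{d-1})$ contains a positive current that is smooth on $P^\circ$. The first assertion follows by letting $\delta\to0$.

\emph{Step 1: a positive form on $P^\circ$.} Apply Lemma \ref{lem:quot} to $\cH$ and the inclusions $W_z\subset W$. It shows that passing from $\Om$ to $\Om_\delta$ raises the excess of a subsheaf of $\cH_z$ by at most $O(\delta)$, uniformly in $z\in P^\circ$ and in the subsheaf. By Lemma \ref{lem:stable}, all the $\cH_z$ are $\Om_\delta$-stable when $\delta$ is small.

Fix a smooth metric $h_0$ on $\cH$. Each $\cH_z$ has a unique metric $h_z$ that is conformal to a Hermite--Einstein metric and has the same determinant as $h_0$. As $\cH_z$ is simple, the implicit function theorem shows that these metrics form a smooth metric $h$ on $q^{-1}(P^\circ)$. Expand the trace-free part of $\frac{i}{2\pi}F_h$ in an orthonormal basis of hermitian endomorphisms. The coefficients $\gamma_j$ are real $(1,1)$-forms that are primitive on the fibres of $q$, and the Chern--Weil form of the discriminant is $\Delta(h)=-r\sum\gamma_j^2$.

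Over a disc in $P^\circ$ the total space has dimension $d+1$. At a point, take an $\Om_\delta$-unitary frame whose last $d$ vectors are tangent to the fibre. If $\gamma$ is primitive on the fibre, then $\gamma^2\wedge\Om_\delta^{d-1}$ is a positive multiple of
\begin{equation}\label{eq:pointwise}
(\tr\gamma)^2-|\gamma|^2=\gamma_{0\bar0}^2-|\gamma|^2\leq0 .
\end{equation}
Hence $T=q_*(\Delta(h)\wedge\Om_\delta^{d-1})$ is a semi-positive form on $P^\circ$.

\emph{Step 2: extension to $P$.} Let $\theta$ be the closed current $q_*(\Delta(h_0)\wedge\Om_\delta^{d-1})$ on $P$. By the Bott--Chern formula, $T=\theta+dd^c\varphi$ on $P^\circ$, where $\varphi(z)$ is a fixed positive multiple of Donaldson's functional of the pair $(h_0|_{W_z},h_z)$. Among metrics with the given determinant, $h_z$ minimises this functional \cite{Don}. Thus $\varphi\leq0$.

For $A$ large, the currents $\theta_+=Aq_*\eta_W^{d+1}$ and $\theta_+-\theta$ are positive. They put no mass on proper analytic subsets, being direct images of smooth forms under a surjective map. The function $\varphi$ is $\theta_+$-plurisubharmonic on $P^\circ$ and bounded above, so it extends with $\theta_++dd^c\varphi\geq0$ on $P$. The current $\theta+dd^c\varphi$ is then positive on $P^\circ$ and is at least $\theta-\theta_+$ everywhere. It is therefore positive on $P$.

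\emph{Step 3: the second class.} The class $g^*\sigma-D$ has $\Om$-degree zero on $W_z$. Subtract $c_\delta\Om_\delta$, with $c_\delta\to0$, so that its $\Om_\delta$-degree is zero, and let $\gamma_0$ be a smooth representative. Solving a Poisson equation on each fibre gives a smooth function $w$ on $q^{-1}(P^\circ)$ such that $\gamma=\gamma_0+dd^cw$ is primitive on the fibres. By (\ref{eq:pointwise}),
$$
0\leq-q_*(\gamma^2\wedge\Om_\delta^{d-1})=-q_*(\gamma_0^2\wedge\Om_\delta^{d-1})+dd^c\varphi,
$$
where now
$$
\varphi=-q_*\big(w(2\gamma_0+dd^cw)\wedge\Om_\delta^{d-1}\big)=-q_*\big(dw\wedge d^cw\wedge\Om_\delta^{d-1}\big)\leq0 .
$$
We conclude as in Step 2.
\end{proof}

\begin{proposition}\label{prop:positivity}
Let $K=K_{Y'}$, and let $\sigma$ be as in Lemma \ref{lem:WP}. Then
\begin{align}
r\xi-c_1(G)+\frac{r-1}2K+(d-1)\Big(\frac\Delta{2\ep^{d-1}}+\frac{r-1}\ep\Big)\beta&\succeq0,\label{eq:pos1}\\
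\sigma+\frac12K+(d-1)\Big(\frac1\ep-\frac{\sigma^2\cdot\beta^{d-2}}{2\ep^{d-1}}\Big)\beta&\succeq0 .\label{eq:pos2}
\end{align}
\end{proposition}

\begin{proof}
We compute the classes of Lemma \ref{lem:WP} over $P^\circ$. There $D$ is the bundle of lines in $p^*TY'$. With $t=-D|_D$, we have $\Om|_D=2\beta+\ep t$, $q_*t^{d-1}=1$ and $q_*t^d=K$. Hence
$$
q_*(D\cdot\Om^{d-1})=\ep^{d-1},\qquad-q_*(D^2\cdot\Om^{d-1})=\ep^{d-1}K+2(d-1)\ep^{d-2}\beta .
$$
For $1\leq j\leq d-1$, the direct image of $D^j$ in $P^\circ\times Y'$ vanishes, because the centre has codimension $d$. So for every $c\in H^4(Y',\R)$,
$$
q_*(g^*c\cdot\Om^{d-1})=(d-1)(c\cdot\beta^{d-2})\,\beta .
$$
Substitute these formulas in (\ref{eq:DeltaH}) and in the expansion of $(g^*\sigma-D)^2$, and divide by $2\ep^{d-1}$.
\end{proof}

Theorem \ref{theo:nef} is the case $V=Y'=Y$ of (\ref{eq:pos1}), in which $P^\circ=P$.

\section{Estimating the Laplace operator}\label{sec:laplace}

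In this section and the next, we fix one of the manifolds $(M,\eta)$ of Lemma \ref{lem:models} and a constant $C_0$. For a sheaf $H$ on one of the submanifolds $Y$, put
$$
\alpha(H)=c_1(H)-\frac{\rk H}2K_Y .
$$
We consider all $Y\subset M$, all $\beta=\pi^*\om$ with $\om\in\cK$, and all reflexive sheaves $H$ on $Y$ that are $2$-stable for $\beta$ and satisfy
\begin{equation}\label{eq:bounds}
r=\rk H,\quad\Delta(H)\cdot\beta^{d-2},\quad|\alpha(H)\cdot\beta^{d-1}|,\quad|\alpha(H)^2\cdot\beta^{d-2}|\ \leq\ C_0 .
\end{equation}
A constant is \emph{uniform} if it does not depend on $(Y,\om,H)$. The letter $C$ denotes uniform constants that may change from line to line.

\subsection{A metric with curvature bounded below}
Let $Y'\to Y$ be a composition of blow-ups with smooth centres over the singular set of $H$, such that the pullback of $H$ modulo torsion is a vector bundle $G$. This bundle is $2$-stable for $\beta$. The singular set of $H$ has codimension at least three, so the numbers in (\ref{eq:bounds}) are unchanged if we replace $H$ by $G$ and $\alpha(H)$ by $\alpha=c_1(G)-\frac r2K_Y$.

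We use the notation of Section \ref{sec:blowup} for $Y'\to V$, and we regard $Y^\circ$ as an open subset of $Y$. Exceptional divisors have zero intersection with $\beta^{d-1}$, and $K_{Y'}-K_Y$ is exceptional.

\begin{proposition}\label{prop:metric}
The bundle $G\otimes K_Y^{-1}$ has a smooth metric over $Y^\circ$ whose curvature is at least $-C\eta$ in the sense of Nakano, and which has the following property. For $U\subset M$ open, let $\cF(U)$ be the space of holomorphic $(d,0)$-forms on $U\cap Y^\circ$, with values in $G\otimes K_Y^{-1}$, that are $L^2$ near each point of $U$. Then $\cF$ is coherent on $M$, and its sections extend to sections of $G(N)$ on $Y'$ for some exceptional divisor $N$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:models}(iii) and (\ref{eq:bounds}), Section \ref{sec:blowup} applies with a uniform $\ep$. In (\ref{eq:pos2}) take $\sigma=\alpha+c\beta$, where the normalising constant $c$ is uniformly bounded. With $\lambda_0=c_1(G)-\frac{r-1}2K_Y$, Proposition \ref{prop:positivity} becomes
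$$
r\xi-\lambda_0+C\beta\succeq0,\qquad\lambda_0+C\beta\succeq0 .
$$
Adding these gives $\xi+C\beta\succeq0$. Let $L=\cO(1)\otimes K_P^{-1}$. Modulo exceptional divisors,
$$
c_1(L)=\xi+(r\xi-\lambda_0)-\frac{r+1}2K_Y .
$$
The classes $C\eta-\beta$ and $C\eta-K_Y$ are nef, being restrictions of nef classes on $M$. Hence $\lambda=c_1(L)+C\eta\succeq0$.

There is an exceptional divisor $N'$ such that $\eta-N'$ is K\"ahler on $Y'$. As $L$ is $p$-ample, $t\lambda+\eta-N'$ is K\"ahler on $P$ for small $t>0$. Add this class to $(1-t)\lambda$, and then add a suitable effective exceptional divisor. We find an integral exceptional divisor $N$ such that $\lambda+\eta+N$ contains a positive current smooth on $P^\circ$. In other words, $L(N)$ has a singular metric $h_L$, smooth on $P^\circ$, with curvature at least $-C\eta$.

Over $Y^\circ$ we have $p_*(K_{P/Y'}\otimes L)=G\otimes K_Y^{-1}$, and we give this bundle the $L^2$ metric. Berndtsson's theorem \cite{Ber} states that, for a proper K\"ahler submersion and a semi-positive line bundle, such a direct image is Nakano semi-positive. Applying it after twisting by a local potential of $C\eta$ gives the curvature bound.

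By Fubini's theorem, $\cF$ is the direct image on $M$ of $K_P\otimes L(N)\otimes\mathcal I(h_L)$, where $\mathcal I(h_L)$ is the multiplier ideal. This sheaf is coherent, and $p_*(K_P\otimes L(N))=G(N)$.
\end{proof}

For $U\subset M$ open, let $L^j(U)$ be the Hilbert space of $L^2$ forms of type $(d,j)$ on $(U\cap Y^\circ,\eta)$ with values in $G\otimes K_Y^{-1}$. We equip it with the maximal closed operator $\delb$, and we let $H_U\subset L^0(U)$ be the kernel.

If $U$ is Stein, then $U\cap Y^\circ$ carries a complete K\"ahler metric, so the H\"ormander--Demailly theorem applies \cite{De82}. It says the following. If the curvature, twisted by a possibly singular weight, is at least $c\eta$ with $c>0$, then each $\delb$-closed $(d,j)$-form $u$ with $j\geq1$ can be written $\delb w$ with $\|w\|^2\leq c^{-1}\|u\|^2$ in the weighted norms.

Fix a finite atlas of $M$, and suppose that the Stein set $U$ lies in a coordinate ball of radius $\rho\leq1$. Using the bounded weight $C|z|^2/\rho^2$, we obtain an operator $R_U$ of degree $-1$ with
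\begin{equation}\label{eq:homotopy}
\|R_U\|\leq C\rho,\qquad\delb R_U+R_U\delb=1-\Pi_U
\end{equation}
on the domain of $\delb$. Here $\Pi_U$ is the orthogonal projection onto $H_U$. The operator $R_U$ vanishes in degree zero. In positive degrees it projects onto $\ker\delb$ and then takes the solution of least norm.

\subsection{Local Bergman kernels}
Let $(u_j)$ be an orthonormal basis of $H_U$. Its elements are sections of $G$. For $y\in U\cap Y^\circ$, the Bergman kernel $B_U(y)$ is the hermitian form $\ell\mapsto\sum|\ell(u_j(y))|^2$ on $G_y^*$. We put $b_U=\sum|u_j|^2$.

The next estimate does not follow from a mean value inequality, because $L^2$ forms can concentrate where $Y$ degenerates. We deduce it from a global volume bound.

\begin{lemma}\label{lem:bergman}
For each open set $U\subset M$ and each compact set $K\subset U$, the integral $\int_{K\cap Y^\circ}b_U\,\eta^d$ is uniformly bounded.
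\end{lemma}

\begin{proof}
The function $b_U$ increases when $U$ shrinks, so we may assume that $U$ is a coordinate ball. Choose finitely many triples of coordinate balls $U_a''\Subset U_a'\Subset U_a$ such that the $U_a''$ cover $M$, with $U_0=U$ and $K\subset U_0''$. Constants may depend on this choice.

\emph{Step 1: comparison.} Let $y\in U_a'\cap U_b'\cap Y^\circ$ and $u\in H_{U_a}$. Let $\chi$ be a cut-off function supported in $U_a\cap U_b$ and equal to $1$ on a ball of uniform radius about $y$. Solve $\delb w=\delb(\chi u)$ on $U_b$ with the weight $2d\log|z-z(y)|+C|z|^2$. Then $w(y)=0$. So $\chi u-w\in H_{U_b}$ has the value $u(y)$ at $y$, and its norm is at most $C\|u\|$. Thus
$$
B_{U_a}(y)\leq C\,B_{U_b}(y).
$$
The same construction, applied to a section defined near $y$, shows that $B_{U_a}$ is positive definite on $U_a\cap Y^\circ$.

\emph{Step 2: a volume bound.} The functions
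$$
\psi_a=\log\det B_{U_a}=\log\sum_{j_1<\dots<j_r}|u_{j_1}\wedge\dots\wedge u_{j_r}|^2
$$
are plurisubharmonic weights on $\det(G(N))$ over the preimage of $U_a$ in $Y'$. By Step 1, $|\psi_a-\psi_b|\leq C_1$ over $U_a'\cap U_b'$, with $C_1$ uniform.

Choose smooth functions $\theta_a$ on $M$ with $\theta_a<-C_1-1$ near $\partial U_a'$. We require $\theta_0=C_1+1$ on $U_0''$. For $a\neq0$, we require $\theta_a\leq0$, with equality on $U_a''$. Then
$$
\psi(y)=\max\{\psi_a(y)+\theta_a(y)\ :\ y\text{ lies over }U_a'\}
$$
is a global weight on $\det(G(N))$, and it equals $\psi_0+\theta_0$ over $U_0''$. For a uniform $C$, the current $\Theta=dd^c\psi+C\eta$ is positive on $Y'$, and it dominates $dd^c\psi_0+\eta$ over $U_0''$.

The integral of $\Theta_{ac}^d$ is at most the volume of the class $[\Theta]$. By Fujita approximation \cite{Bou} and the Khovanskii--Teissier inequality, this volume is at most $([\Theta]\cdot\beta^{d-1})^d/(\beta^d)^{d-1}$. The divisor $N$ does not contribute to $[\Theta]\cdot\beta^{d-1}$. Hence
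\begin{equation}\label{eq:volume}
\int_{U_0''\cap Y^\circ}(dd^c\psi_0+\eta)^d\leq C .
\end{equation}

\emph{Step 3: a covering argument.} The sections $u_{j_1}\wedge\dots\wedge u_{j_r}$ define a holomorphic map $\Phi$ from $U\cap Y^\circ$ to a projective Hilbert space, and $dd^c\psi_0$ is the pullback of the Fubini--Study form. These sections generate a coherent ideal. After principalising it, $\Phi$ extends to a modification $Y''$ of the part of $Y'$ over $U_0''$.

For $y\in K\cap Y^\circ$, consider on $Y''$ the function
$$
\varrho_y=|z-z(y)|^2+\tan^2\angle(\Phi,\Phi(y)).
$$
Where it is finite, it is the squared norm of a holomorphic map to a Hilbert space, so $\log\varrho_y$ is plurisubharmonic. Fix $0<s<1/20$ smaller than the distance from $K$ to $\partial U_0''$. The set $\{\varrho_y<s^2\}$ is relatively compact in $Y''$, and on it $dd^c\varrho_y\leq C(dd^c\psi_0+\eta)$. Lelong's monotonicity formula \cite[Chapter III, \S5]{DeB} gives
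$$
\int_{\{\varrho_y<s^2\}}(dd^c\varrho_y)^d\geq c_ds^{2d},
$$
with $c_d>0$ depending only on $d$. Two such sets are disjoint if their centres are at least $10s$ apart for the distance $|z(y)-z(y')|+\angle(\Phi(y),\Phi(y'))$. By (\ref{eq:volume}), there are therefore points $y_1,\dots,y_m$, with $m\leq C$, such that each $y\in K\cap Y^\circ$ satisfies $\angle(\Phi(y),\Phi(y_i))\leq\pi/4$ for some $i$.

Let $\Lambda_y\subset H_U$ be the $r$-plane orthogonal to the sections that vanish at $y$, and put $H'=\sum\Lambda_{y_i}$. The cosine of $\angle(\Phi(y),\Phi(y_i))$ is the product of the cosines of the principal angles between $\Lambda_y$ and $\Lambda_{y_i}$. So the projection onto $H'$ retains at least half of the squared norm of every vector of $\Lambda_y$. This means that $B_U(y)$ is at most twice the Bergman kernel of $H'$. Taking traces and integrating, we bound our integral by $C\dim H'\leq Crm$.
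\end{proof}

\subsection{Counting eigenvalues}
Let $\Box=\delb\,\delb^*+\delb^*\delb$ be the self-adjoint Laplace operator on $L^\bullet(M)$.

\begin{proposition}\label{prop:count}
For each $\lambda>0$, the spectral subspace of $\Box$ for the interval $[0,\lambda^2]$ has uniformly bounded dimension.
\end{proposition}

\begin{proof}
Cover $M$ by coordinate balls $U_a$ of radius $\rho$, with a partition of unity $(\chi_a)$. We can arrange that the number of overlaps and the quantities $\rho|d\chi_a|$ are bounded independently of $\rho$. Form the \v Cech complex $\bigoplus L^j(U_{a_0\dots a_k})$ with total differential $\mathbf d=\delta+\delb$, where $\delb$ carries the sign $(-1)^k$. Let $R$ and $\Pi$ be given on each summand by (\ref{eq:homotopy}), with the same sign for $R$. The operators $\delta R$ and $R\delta$ are nilpotent. Put
$$
\mathbf R=R(1+\delta R)^{-1}=(1+R\delta)^{-1}R .
$$
Expanding, with $\delta^2=0$ and $\delta\delb+\delb\delta=0$, we find
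$$
(1+R\delta)(1-\mathbf d\mathbf R-\mathbf R\mathbf d)(1+\delta R)=1-\delb R-R\delb=\Pi .
$$
Since $R\delta\Pi=0$, it follows that $1-\mathbf d\mathbf R-\mathbf R\mathbf d=\Pi(1+\delta R)^{-1}$.

Let $\iota$ be the restriction from $L^\bullet(M)$ to $0$-cochains. The collating map
$$
\kappa(c)=\sum\chi_{a_0}\,\delb\chi_{a_1}\wedge\dots\wedge\delb\chi_{a_k}\wedge c_{a_0\dots a_k}
$$
is a chain map with $\kappa\iota=1$. Hence, on the domain of $\delb$,
$$
1=\delb\Gamma+\Gamma\delb+S,\qquad\Gamma=\kappa\mathbf R\iota,\quad S=\kappa\Pi(1+\delta R)^{-1}\iota .
$$
The component of $\mathbf R\iota$ in \v Cech degree $k$ has norm at most $C\rho^{k+1}$, and on that degree $\kappa$ has norm at most $C\rho^{-k}$. Thus $\|\Gamma\|\leq C\rho$. We fix a uniform $\rho$ for which $\|\Gamma\|\leq1/(4\lambda)$. The operator $\kappa\Pi$ multiplies holomorphic sections by fixed compactly supported forms. By Lemma \ref{lem:bergman}, the Hilbert--Schmidt norm of $S$ is uniformly bounded.

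If $u$ lies in the spectral subspace, then $\|\delb u\|$ and $\|\delb^*u\|$ are at most $\lambda\|u\|$. Therefore
$$
\|u\|^2=\langle\Gamma u,\delb^*u\rangle+\langle\Gamma\delb u,u\rangle+\langle Su,u\rangle\leq\tfrac12\|u\|^2+\|Su\|\,\|u\| .
$$
So $\|Su\|\geq\frac12\|u\|$, and the dimension is at most $4\|S\|_{HS}^2$.
\end{proof}

\section{The perturbation argument}\label{sec:perturbation}

We now show that the sheaves $\cF$ of Proposition \ref{prop:metric} form a bounded set.

A \emph{flat superconnection} on a smooth graded vector bundle $\mathcal V$ is a square-zero operator of total degree one on $\Om^{0,\bullet}(\mathcal V)$ that satisfies the Leibniz rule for $\delb$. We use two results of Block \cite{Blo}, see also \cite{BSW}. First, a flat superconnection is locally isomorphic to the Dolbeault complex of a bounded complex of free sheaves, so its cohomology sheaves are coherent. Second, on a compact complex manifold every coherent sheaf is resolved by a flat superconnection.

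\begin{lemma}\label{lem:kuranishi}
Consider a set of flat superconnections $\delb+B$ on a fixed trivial graded bundle over $M$, with $B$ bounded in every $C^k$ norm. Then their cohomology sheaves form a bounded set.
\end{lemma}

\begin{proof}
The closure of this set is compact in $C^\infty$. It is thus enough to treat a neighbourhood of one flat superconnection, and we follow Kuranishi \cite{Kur}.

The superconnection induces a differential $d_0$ on $\Om^{0,\bullet}(M,\End\mathcal V)$, graded by total degree. This complex has the same symbol as $\delb$, so it is elliptic. Let $\mathbf G$ be its Green operator. By the implicit function theorem, each nearby flat superconnection is conjugate, under an invertible element of degree zero, to a small perturbation $b$ with
$$
d_0b+b^2=0,\qquad d_0^*b=0 .
$$
The map $b\mapsto b+d_0^*\mathbf G(b^2)$ is a local biholomorphism of a Sobolev space of high order, and it sends these solutions to harmonic elements. So they form a holomorphic family of smooth superconnections, parametrised by a finite-dimensional analytic set.

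Pull this family back to a resolution $T$ of the parameter space. We obtain a flat superconnection on $M\times T$, and only a compact part of $T$ is needed. By generic flatness, its cohomology sheaves commute with restriction to the fibres over a dense Zariski open subset of $T$. Induction on $\dim T$ completes the proof.
\end{proof}

\begin{proposition}\label{prop:stablecase}
As $(Y,\om,H)$ varies subject to (\ref{eq:bounds}), with $H$ reflexive and $2$-stable, the reflexive hulls on $V$ of the sheaves $\pi_*H$ form a bounded set of sheaves on $X$.
\end{proposition}

\begin{proof}
The sheaves $\pi_*\cF$ and $\pi_*H$ agree outside a subset of codimension two of $V$. They therefore have the same reflexive hull, namely $\cHom(\cHom(\pi_*\cF,\cA),\cA)$. By Section \ref{sec:bounded}, it is enough to show that the sheaves $\cF$ are bounded on $M$.

\emph{Step 1: a fixed kernel.} Resolve the structure sheaf $\cO_{\mathrm{diag}}$ of the diagonal of $M\times M$ by a flat superconnection on a graded bundle $\mathcal V$. For each $j$, choose a smooth bundle $\mathcal W^j$ with $\mathcal V^j\oplus\mathcal W^j$ trivial, and a $(0,1)$-connection $\nabla$ on it. On two copies of $\mathcal W^j$, placed in degrees $j-1$ and $j$, the operator
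$$
\begin{pmatrix}\nabla&-\nabla^2\\1&-\nabla\end{pmatrix}
$$
is a contractible flat superconnection. Add all of these to $\mathcal V\oplus\mathcal V[1]$. We obtain a flat superconnection $\delb+A$ on a \emph{trivial} graded bundle $\C^m$, and it resolves $\cO_{\mathrm{diag}}\oplus\cO_{\mathrm{diag}}[1]$. It depends only on $M$.

\emph{Step 2: recovering $\cF$.} Let $\mathcal D(U)\subset L^\bullet(U)$ be the domain of $\delb$, with its graph norm. Let $\cN$ be the complex of sheaves on $M\times M$ generated by
$$
U_1\times U_2\longmapsto\Om^{0,\bullet}\big(U_2,\mathcal D(U_1)\big).
$$
For Stein sets, $\mathrm{pr}_1^*\cF(U_1\times U_2)$ is the space of holomorphic maps from $U_2$ to the Fr\'echet space $\cF(U_1)$. By the closed graph theorem, the topology of $\cF(U_1)$ is given by our local $L^2$ norms. So (\ref{eq:homotopy}) and the Dolbeault lemma show that $\cN$ is a fine resolution of $\mathrm{pr}_1^*\cF$.

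The complex $\cN$ is a module over the $(0,\bullet)$-forms on $M\times M$, so we can tensor it with $(\C^m,\delb+A)$. The sheaves $\mathrm{pr}_1^*\cF$ and $\cO_{\mathrm{diag}}$ are Tor-independent. By the local description of superconnections, the cohomology of the tensor product consists of two copies of $\cF$ on the diagonal, in degrees $-1$ and $0$. We now push forward to the second factor, whose variable we call $x$. This shows that $\cF$ is the zeroth cohomology sheaf of the complex
\begin{equation}\label{eq:hilbert}
U\longmapsto\Big(\Om^{0,\bullet}\big(U,\mathcal D(M)\otimes\C^m\big),\ \delb_x+\delb+A\Big).
\end{equation}
Here $A$ acts by multiplication by fixed smooth forms. As an operator on $L^\bullet(M)\otimes\C^m$ with values in forms in $x$, it is uniformly bounded, and so are all its derivatives in $x$.

\emph{Step 3: reduction to finite rank.} Fix a uniform $\lambda>2\sup_x\|A\|$. Let $\Pi$ be the spectral projection of $\Box$ for $[0,\lambda^2]$, and put $\Gamma=\delb^*\Box^{-1}(1-\Pi)$. Then
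$$
1-\Pi=\delb\Gamma+\Gamma\delb,\qquad\Gamma^2=\Gamma\Pi=\Pi\Gamma=0,\qquad\|\Gamma\|\leq1/\lambda .
$$
The operator $1+\Gamma A$ is invertible by a Neumann series. Its inverse preserves $\mathcal D(M)\otimes\C^m$, because $\Gamma$ maps $L^\bullet(M)$ continuously into $\mathcal D(M)$. By the homological perturbation lemma \cite{Cra}, the complex (\ref{eq:hilbert}) is $\cO_M$-linearly homotopy equivalent to the flat superconnection
$$
\delb_x+\delb\,\Pi+\Pi A(1+\Gamma A)^{-1}\Pi
$$
on the trivial bundle with fibre $(\operatorname{Im}\Pi)\otimes\C^m$.

By Proposition \ref{prop:count}, this fibre has finitely many possible graded dimensions. We have $\|\delb\,\Pi\|\leq\lambda$, and the last term is uniformly bounded with all its derivatives in $x$. After choosing orthonormal bases, Lemma \ref{lem:kuranishi} applies.
\end{proof}

\section{Pure sheaves}\label{sec:proof}

It remains to cut a pure sheaf into pieces to which Proposition \ref{prop:stablecase} applies. We consider sets of pairs $(E,\om)$ with $\om\in\cK$, and constants may depend on the set but not on the pair. We abbreviate
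$$
a_j=\deg^\om_{d-j}.
$$
A set of pairs, with $E$ pure of dimension $d\geq1$, is \emph{admissible} if there is a constant $C$ with
$$
a_0(E)\leq C,\qquad a_1(E)\geq-C,\qquad a_1(F)\leq C\ \text{ for all }F\subset E .
$$
In that case $a_1$ is bounded below on the quotients of $E$. If $F\subset E$ is saturated and $a_1(F)$ is bounded below, then $F$ and $E/F$ again range over admissible sets.

\subsection{Tensor products}
We first compare a sheaf with its pullbacks. Let $E$ be torsion-free of rank $r$ on a variety $Z$ as in Lemma \ref{lem:models}. Let $\overline E$ and $\widetilde E$ be its pullbacks to $V$ and to $Y$, modulo torsion. The sheaf $\overline E$ is locally free in codimension one, and $\pi$ is an isomorphism over a subset of $V$ whose complement has codimension at least two. Hence
\begin{equation}\label{eq:conductor}
\gc\overline E\subset E\subset\overline E,\qquad a_1(\overline E/\gc\overline E)=r\,a_1(\cA/\gc)\leq Cr,\qquad a_1(\overline E)=\alpha(\widetilde E)\cdot\beta^{d-1}.
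\end{equation}
In particular, $a_1(E)$ and $c_1(\widetilde E)\cdot\beta^{d-1}$ differ by at most $Cr$.

\begin{lemma}\label{lem:tensor}
Let $\gB$ be a bounded set on $X$, and let $d\geq1$. Suppose that $\dim E\leq d$, that $a_0(E)\leq C$, and that $a_1\geq-C$ on all quotients of $E$. Then $a_1\geq-C'$ on all quotients of $B\otimes E$ for $B\in\gB$, where $C'$ depends only on $X$, $\cK$, $\gB$ and $C$.
\end{lemma}

\begin{proof}
If $\dim E<d$, then $a_1\geq0$ on these quotients. Suppose next that $E$ is an $\cO_Z$-module with support $Z$, where $Z$ is reduced and irreducible of dimension $d$. Removing torsion lowers $a_1$, so we may assume that the quotient $Q$, and then $E$, is torsion-free on $Z$. By (\ref{eq:conductor}), $\mu_{\min}(\widetilde E)$ is bounded below. By Lemma \ref{lem:quot}, so is $\mu_{\min}$ of the pullback of $B$. The rank of $Q$ is bounded, so Lemma \ref{lem:ineq}(iii) and (\ref{eq:conductor}) bound $a_1(Q)$ from below.

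In general, let $Z$ be a $d$-dimensional component of the support of $E$. Let $E_0\subset E$ be the subsheaf annihilated by $I=I_Z$. It has dimension $d$, because $I$ acts nilpotently on $E$ at the general point of $Z$. There is an exact sequence
$$
(B\otimes I)\otimes(E/E_0)\longrightarrow B\otimes E\longrightarrow B\otimes(E/IE)\longrightarrow0 .
$$
A quotient of the middle term is an extension of quotients of the outer terms. The right-hand term was treated above. In the left-hand term, $B\otimes I$ lies in a bounded set, and $a_0(E/E_0)$ is smaller than $a_0(E)$ by a definite amount. We conclude by an induction with a bounded number of steps.
\end{proof}

\subsection{Filtrations}

\begin{proposition}\label{prop:filtration}
On an admissible set, $a_2$ is bounded above. If $a_2$ is also bounded below, then each $E$ has a filtration of bounded length whose factors embed in members of a fixed bounded set.
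\end{proposition}

\begin{proof}
\emph{Step 1: $E$ is torsion-free on a normalisation $V$.} We first claim that
\begin{equation}\label{eq:GRR}
a_2(E)\leq\big(\ch(\widetilde E)\Td(Y)\big)_2\cdot\beta^{d-2}+C .
\end{equation}
The injection $E\to\pi_*\widetilde E$ has cokernel of dimension at most $d-2$, so $a_2(E)\leq a_2(\pi_*\widetilde E)$. For $j\geq1$, the sheaf $R^j\pi_*\widetilde E$ has dimension at most $d-1-j$. By functoriality of $\tau$, it remains to bound $a_2(R^1\pi_*\widetilde E)$ from above.

Over a general point of a $(d-2)$-dimensional component of the support of $R^1\pi_*\widetilde E$, the fibre of $\pi$ is a curve. The sheaf $\widetilde E$ is locally free at all but finitely many points of this curve, and it is generated by local sections of $E$. So $r$ general sections define an injection $\cO_Y^r\to\widetilde E$ whose cokernel has finite support on the curve. Near our point, $R^1\pi_*\widetilde E$ is therefore a quotient of $(R^1\pi_*\cO_Y)^r$. This gives $a_2(R^1\pi_*\widetilde E)\leq r\,a_2(R^1\pi_*\cO_Y)\leq C$, and proves (\ref{eq:GRR}).

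By (\ref{eq:conductor}), the function $\alpha(\cdot)\cdot\beta^{d-1}$ is bounded above on the subsheaves of $\widetilde E$, and it is bounded below on $\widetilde E$ itself. If $\widetilde E$ is not $2$-stable, it has a saturated subsheaf of intermediate rank with excess greater than $-2$. This subsheaf and the quotient satisfy bounds of the same kind. After at most $r$ such steps, we obtain a filtration of $\widetilde E$ with torsion-free $2$-stable factors $H_j$, for which the numbers $|\alpha(H_j)\cdot\beta^{d-1}|$ are bounded.

With $r_j=\rk H_j$, we have
$$
\big(\ch(H_j)\Td(Y)\big)_2=\frac{\alpha(H_j)^2-\Delta(H_j)}{2r_j}+r_j\Big(\Td_2(Y)-\frac{K_Y^2}8\Big).
$$
Hence (\ref{eq:GRR}) yields
$$
a_2(E)\leq C+\sum_j\frac{\alpha(H_j)^2\cdot\beta^{d-2}-\Delta(H_j)\cdot\beta^{d-2}}{2r_j}.
$$
By Lemma \ref{lem:ineq},
$$
\alpha(H_j)^2\cdot\beta^{d-2}\leq C,\qquad\Delta(H_j)\cdot\beta^{d-2}\geq\Delta(H_j^{**})\cdot\beta^{d-2}\geq0 .
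$$
So $a_2(E)$ is bounded above. If it is also bounded below, then all the $H_j^{**}$ satisfy (\ref{eq:bounds}) for a fixed $C_0$. The factors of the induced filtration of $E\subset\pi_*\widetilde E$ embed in the reflexive hulls of the sheaves $\pi_*H_j^{**}$. These are bounded by Proposition \ref{prop:stablecase}.

\emph{Step 2: $E$ is torsion-free on a reduced irreducible $Z$.} We look for an $\cA$-module $E'$ with
$$
\gc\overline E\subset E'\subset\overline E,\qquad a_2(E')\geq a_2(E)-C .
$$
If $d=1$, take $E'=\overline E$. Otherwise let $S=E/\gc\overline E$. It has dimension at most $d-1$, and $a_1(S)\leq C$.

Divide $S$ by its maximal subsheaf of dimension at most $d-2$. Let $S_+\subset S$ be the preimage of the part of the Harder--Narasimhan filtration of this quotient that has non-negative slopes. Then $a_2(S_+)\geq a_2(S)$, and $a_2\geq0$ on all quotients of $S_+$. Let $\cA S_+$ be the $\cA$-submodule of $\overline E/\gc\overline E$ generated by $S_+$. The sheaf $\cA S_+/S_+$ is a quotient of $\cA\otimes S_+$. By Lemma \ref{lem:tensor} in dimension $d-1$, it satisfies $a_2\geq-C$. So the preimage $E'$ of $\cA S_+$ in $\overline E$ has the required properties.

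By (\ref{eq:conductor}), the sheaves $E'$ form an admissible set. Step 1 bounds $a_2(E')$ from above, and hence $a_2(E)$. If $a_2(E)$ is bounded below, then so is $a_2(E')$. Step 1 then gives a filtration of $E'$ with torsion-free factors $E_j'\subset B_j$, where the $B_j$ are bounded. Saturate this filtration in $\overline E$ and intersect it with $E$. The new factors $E_j$ satisfy $\gc E_j\subset E_j'$. They therefore embed in the sheaves $\cHom(\gc,B_j)$, which are bounded.

\emph{Step 3: the general case.} Let $Z$ be a component of the support of $E$, and let $F$ be the saturation of $I_ZE$ in $E$. The quotient $E/F$ is non-zero and torsion-free on $Z$. By Lemma \ref{lem:tensor},
$$
a_1(F)\geq a_1(I_ZE)\geq-C .
$$
So $F$ and $E/F$ range over admissible sets. Each repetition of this construction lowers $a_0$ by a definite amount. We thus obtain a filtration of bounded length whose factors are as in Step 2. On these factors $a_2$ is bounded above. If their sum $a_2(E)$ is bounded below, then $a_2$ is bounded below on each factor, and Step 2 refines the filtration as required.
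\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
If $d=0$, the sheaves are quotients of a fixed free sheaf, and Theorem \ref{theo:toma} applies. Let $d\geq1$. Pair each $E\in\gE$ with a form $\om$ given by (ii). The resulting set is admissible, and $a_2$ is bounded on it.

By Proposition \ref{prop:filtration}, $E$ has a filtration of bounded length whose graded sheaf $\bigoplus E_j$ embeds in a member $B$ of a bounded set. The cokernel $Q$ satisfies $\tau(Q)=\tau(B)-\tau(E)$. By (i), its degrees with respect to any fixed form in $\cK$ are bounded. Theorem \ref{theo:toma} shows that the sheaves $Q$ are bounded. Hence so are the kernels $\bigoplus E_j$ of the maps $B\to Q$, their summands $E_j$, and the iterated extensions $E$.
\end{proof}

\subsection{Proof of the corollaries}
On a manifold, the Chern character determines $\tau$. A compact subset of the K\"ahler cone is contained in the convex hull of finitely many K\"ahler classes. On that hull the slopes $\mu^\om(E)$ are bounded, so semi-stability implies condition (ii) of Theorem \ref{theo:main}. This gives Corollary \ref{cor:uniform}.

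For Corollary \ref{cor:compact}, recall that stable sheaves are simple and that stability is open \cite{To21}. The coarse moduli space therefore exists, as an open subspace of the moduli space of simple sheaves \cite{KO}. For the degrees defined by a K\"ahler form, Toma proves that a coarse moduli space of semi-stable sheaves is compact provided that the sheaves it parametrises are bounded (\cite[Theorem 5.1]{To20}, together with \cite{To21}). Gieseker semi-stable sheaves are semi-stable in our sense, so this hypothesis holds by Corollary \ref{cor:uniform}.

\end{document}
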